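\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\ns}{{}^{*}}
\DeclareMathOperator{\Sch}{Sch}

\begin{document}

\title{Skolem Meets Dynamical Mordell--Lang}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Skolem Problem for linear recurrence sequences has recently been
shown decidable, by means of an effective form of Vojta's height
inequality. For non-linear recurrences even the analogue of the
Skolem--Mahler--Lech theorem is open: it is the dynamical
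Mordell--Lang conjecture.

We settle both questions for systems with separated variables,
$u_i(n+1)=f_i(u_i(n))$, where $f_1,\ldots,f_N$ are arbitrary
non-constant rational functions and all data are algebraic. The
indices at which such sequences satisfy given polynomial equations
form a finite set together with finitely many arithmetic progressions,
and these can be computed. If every $f_i$ has degree at least two,
then each sequence may be given its own index, and the set of
solutions is semilinear and computable. The proof combines Vojta's
inequality, which we quote, with differential invariants of algebraic
relations and with equidistribution of points of small height.
\end{abstract}

\maketitle

\section{Introduction}

The terms of a linear recurrence sequence (LRS) of algebraic numbers
can be written as
\begin{equation}
u_n=\sum_{i=1}^s Q_i(n)\alpha_i^n ,
\label{eq:lrs}
\end{equation}
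where the $Q_i$ are polynomials. The Skolem--Mahler--Lech theorem says
that the zeros of such a sequence consist of finitely many arithmetic
progressions and finitely many further indices. The Skolem Problem is
to decide whether there are any zeros at all. In the language of
programs, it asks whether a loop with linear updates ever reaches a
given hyperplane.

For four decades an algorithm was known only up to order~4. Luca,
Maynard, Noubissie, Ouaknine, and Worrell~\cite{LMNOW} treated all
orders by restricting the index to a set of lower density at least
$1/8$, and density one was reached unconditionally in~\cite{LOW26}. In
December 2026 the problem was shown decidable in
full~\cite{AAC,Bac,Goe,JH,Kra}. Several of these proofs rest on the
effective form of Vojta's inequality established in~\cite{OAI}.

By~\eqref{eq:lrs}, an LRS is a polynomial in the sequences $n$ and
$\alpha_i^n$, each of which arises by iterating a map of degree one.
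In the present paper we remove the restriction on the degree. A
\emph{separated system} consists of sequences $u_1,\ldots,u_N$ in
$\PP^1(\Qb)$ given by
\begin{equation}
u_i(0)=a_i,\qquad u_i(n+1)=f_i(u_i(n)),
\label{eq:system}
\end{equation}
where $f_1,\ldots,f_N\in\Qb(z)$ are non-constant. Let
$V\subseteq(\PP^1)^N$ be Zariski closed and defined over $\Qb$. Our
first main result is that the set of $n$ with
$(u_1(n),\ldots,u_N(n))\in V$ is the union of a finite set and
finitely many arithmetic progressions, and that it can be computed.
Our second is that, if all $f_i$ have degree at least two, then
\[
\{(n_1,\ldots,n_N)\in\N^N:(u_1(n_1),\ldots,u_N(n_N))\in V\}
\]
is semilinear and can be computed. Thus Hilbert's Tenth Problem is
decidable when the unknowns range over orbits of non-linear rational
maps. The hypothesis on the degrees cannot be dropped here, since
$f_i(z)=z+1$ gives back the usual problem. Both results are stated in
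Theorem~\ref{thm:main}.

Leaving computability aside, the first result is the dynamical
Mordell--Lang conjecture~\cite{GT,BGT16} for coordinatewise maps of
$(\PP^1)^N$ over $\Qb$. The conjecture is known for \'etale
maps~\cite{BGT10} and for polynomial maps of the affine plane over
$\Qb$~\cite{Xie}. For coordinatewise maps, Skolem's $p$-adic method
needs a prime modulo which the orbits eventually avoid the critical
points. It has succeeded under restrictions on the maps or their
critical orbits~\cite{BGKT,BGHKST}. Other methods cover curves when
the $f_i$ are polynomials~\cite{GTZ08,GTZ12,Xie}. The question with
independent indices goes back to Ghioca, Tucker, and
Zieve~\cite{GTZ12}, who answered it for polynomials and lines;
Pakovich~\cite{Pak} treated intersections of two orbits for a class of
rational maps. We know of no earlier result that covers arbitrary maps
and arbitrary $V$, even assuming Vojta's inequality.

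That inequality does not apply directly. In the linear case the
numbers $\alpha_i^n$ are $S$-units, and one is led to integral points
on varieties of log general type. An orbit of $z+1/z$ has no such
structure, and $V$ may be a hyperplane. What remains is that $u_i(n)$
is algebraically dependent on each $u_i(n-j)$, whose height is smaller
by the factor $(\deg f_i)^j$. We sketch how this is used.

Suppose that three or more terms satisfy a minimal algebraic relation
at a very large index. Vojta's inequality bounds the heights of the
partial derivatives of the relation, with constants independent of its
degree. Certain combinations of these derivatives are unchanged when
each $u_i(n)$ is replaced by $u_i(n-j)$. Letting $j$ grow, we find
that they have negligible height, and so behave as constants. The
resulting differential equations produce a projective connection on
$\PP^1$ whose pull-backs under the iterates of $f_i$ have boundedly
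many poles. This forces $f_i$ to come from an algebraic group. A
relation between two terms has no such invariants. Instead it gives a
tower of curves of genus at most one. These curves contain many
holomorphic graphs, and we show that for infinitely many distinct
curves this contradicts equidistribution, unless again the maps come
from groups.

Several ingredients are borrowed. The use of infinite indices and
proof search follows~\cite{OAI,Bac,JH}, and Lemma~\ref{lem:der} is a
form of the arithmetic Jacobian estimate of~\cite{OAI};
compare~\cite[Lemma~2.2]{Bac}. The differential invariants are in the
spirit of classical web geometry, and Claim~\ref{claim:sch} is related
to Casale's classification of rational maps preserving a geometric
structure~\cite{Cas}. The counting of graphs comes from the theory of
laminar currents~\cite{Duj}, and Levin's theorem was combined with
equidistribution by Ghioca, Nguyen, and Ye~\cite{GNY}. Medvedev and
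Scanlon~\cite{MS} proved that, away from groups, \emph{invariant}
varieties are governed by relations between two coordinates. Our main
task is to obtain such a conclusion when no invariance is known.

Vojta's inequality is quoted from a recent preprint, which is
accompanied by a Lean formalisation; we do not reprove it. Our
algorithm comes with no bound on its running time, and we do not treat
non-linear recurrences with coupled variables.
Section~\ref{sec:main} deduces the main theorem from three
propositions, which are proved in Sections~\ref{sec:der}
and~\ref{sec:curves}.

\section{Background}

Throughout, $\N=\{0,1,\ldots\}$. A subset of $\N^N$ is \emph{linear}
if it has the form $\bs m+\N\bs v_1+\cdots+\N\bs v_r$, and
\emph{semilinear} if it is a finite union of linear sets. The
semilinear sets are those definable in Presburger arithmetic.

\subsection{Heights}
\label{sec:heights}

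We write $h$ for the absolute logarithmic Weil height, and $h_D$ for
an explicitly presented height attached to a divisor $D$ on a
projective variety. Up to $O(1)$, the function $h_D$ is additive in
$D$, functorial, and depends only on the class of $D$. If $D$ is
effective then $h_D$ is bounded below off its support. All these
constants can be computed; see~\cite[Chapter~2]{BG}.

The following is the case of rational points and empty divisor
of~\cite[Theorem~A]{OAI}; see also~\cite[Section~2.3]{Kra}.

\begin{theorem}[Vojta's inequality]
\label{thm:vojta}
Given a smooth projective variety $X$ over a number field $K$, a
canonical divisor $K_X$, an ample divisor $A$, presentations of their
heights, and a rational $\varepsilon>0$, one can compute a proper
closed subset $X'\subset X$ and an integer $C$ such that
\[
h_{K_X}(P)\le\varepsilon h_A(P)+C\qquad(P\in X(K)\setminus X').
\]
\end{theorem}

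\subsection{Rational maps}

Let $f\in\Qb(z)$ have degree $d\ge2$, and write $f^n$ for its $n$-th
iterate. The canonical height satisfies $\hat h_f=h+O(1)$ and
$\hat h_f\circ f=d\hat h_f$. It vanishes exactly at the points with
finite orbit~\cite[Chapter~3]{Sil}.

By a \emph{one-dimensional group} we mean $\mathbb G_m$ or an elliptic
curve $y^2=x^3+Ax+B$, written additively in both cases. On
$\mathbb G_m$ we let $x=y$ be the usual coordinate, so that $dx/y$ is
always an invariant differential. We call $f$ \emph{special} if there
are a one-dimensional group $G$, a non-constant morphism
$\pi:G\to\PP^1$, an endomorphism $\alpha$ of $G$, and $\tau\in G$ with
$f(\pi(g))=\pi(\alpha g+\tau)$. These are the maps conjugate to a
power map, a Chebyshev polynomial up to sign, or a Latt\`es map. We
view $\alpha$ as a rational or imaginary quadratic integer; it
satisfies $|\alpha|>1$. Every point with infinite orbit lies in
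$\pi(G)$. A map of degree at least two that is not special is
\emph{ordinary}.

Let $\deg_p f$ denote the local degree at $p$. We use the following
characterisation~\cite[Section~9]{DH},~\cite[Section~4]{Mil}.

\begin{theorem}
\label{thm:orbifold}
Suppose that $r:\PP^1(\CC)\to\{1,2,\ldots,\infty\}$ equals $1$ outside
a finite set and that $r(f(p))=(\deg_pf)\,r(p)$ for all $p$. Then $f$
is special.
\end{theorem}

Fix an embedding $\Qb\subset\CC$. The equilibrium measure $\mu_f$ is a
probability measure with continuous local potentials and no atoms. Its
support is the Julia set, and $f^*\mu_f=d\mu_f$. The next result is a
case of Levin's theorem~\cite{Lev}; see also~\cite{GNY}.

\begin{theorem}
\label{thm:levin}
Let $f$ be ordinary and let $D$ be a disc centred on its Julia set. If
holomorphic maps $\phi_s:D\to\PP^1$ converge uniformly to the identity
and satisfy $\phi_s^*\mu_f=\mu_f$ on $D$, then $\phi_s$ is the
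identity for all large $s$.
\end{theorem}

A sequence of points is \emph{generic} if every proper closed subset
contains only finitely many of its terms. We need two cases of Yuan's
equidistribution theorem~\cite[Theorem~3.1]{Yua}.

\begin{theorem}
\label{thm:yuan}
Let $f,g\in K(z)$ have degree at least two, where $K$ is a number
field. For a generic sequence in $\PP^1(\Qb)$ with $\hat h_f\to0$, the
Galois orbits over $K$ equidistribute to $\mu_f$. For a generic
sequence $(x_s,y_s)$ in $(\PP^1\times\PP^1)(\Qb)$ with
$\hat h_f(x_s)+\hat h_g(y_s)\to0$, they equidistribute to
$\mu_f\times\mu_g$.
\end{theorem}

\subsection{Infinite indices}
\label{sec:models}

Let $T$ be Zermelo set theory with choice, extended by one axiom for
each run of the algorithm in Theorem~\ref{thm:vojta}. The axiom
asserts the inequality for the computed $X'$ and $C$. The theory $T$
is computably enumerable. It holds in $V_{\omega+\omega}$, so every
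arithmetical sentence that it proves is true.

We fix a model $M$ of $T$ and reason about it from outside. Actual
objects with a finite description, such as integers, number fields,
varieties, and semilinear sets, are called \emph{standard}. Their
counterparts in $M$ are marked with a star when necessary. An element
$H\in\ns\mathbb R$ is \emph{infinite} if it exceeds every standard
integer. We write $O(H)$ for a quantity bounded by some standard
multiple of $H$, and $o(H)$ for one bounded by every positive standard
rational multiple of $H$.

The constants of Section~\ref{sec:heights} are certified by finite
computations. So are positive lower bounds for non-zero canonical
heights and regulators, and the lists of elements of bounded height in
a number field $K$. Hence, for standard data, these facts hold in $M$
with standard constants. In particular, each element of
$\ns K\setminus K$ has infinite height.

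For infinite $H$ we have subfields
\[
K\ \subseteq\ k_H:=\{z\in\ns K:h(z)=o(H)\}\ \subseteq\
L_H:=\{z\in\ns K:h(z)=O(H)\}.
\]
Each of the three is algebraically closed in $\ns K$, because the
height of a root of a monic polynomial is at most $\log2$ plus the sum
of the heights of the coefficients. For $z\in L_H$ let $\|z\|$ be the
real number infinitely close to $h(z)/H$. Thus $\|z\|=0$ if and only
if $z\in k_H$.

The \emph{locus} of a point with coordinates in $\ns K$ over a
subfield $F$ is the smallest closed set defined over $F$ that contains
the point. Over any of the three fields above, loci are geometrically
irreducible.

We shall meet two kinds of points. An \emph{ordinary term} is an
element $f^n(a)\in\ns K$, where $f\in K(z)$ is ordinary,
$a\in\PP^1(K)$ has infinite orbit, and $n\in\ns\N$ is infinite. For
standard $j$,
\begin{equation}
h(f^{n-j}(a))=(\deg f)^{-j}\,h(f^n(a))+O(1).
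\label{eq:back}
\end{equation}

Next, let $G$ be a \emph{product group}, that is, a finite product of
one-dimensional groups over $K$. Let $\Gamma\subseteq G(K)$ be a
standard finitely generated subgroup, and write
$\Gamma\cong\Z^r\times\Delta$ with $\Delta$ finite. A \emph{group
point} is an element $\bs g$ of $\ns\Gamma\cong\ns\Z^r\times\Delta$.
Let $h(\bs g)$ be the sum of the heights of its $x$-coordinates. The
usual properties of the Weil and N\'eron--Tate heights give the
following.
\begin{enumerate}
\item[(G1)] The $r$ integer coordinates of $\bs g$ are
$O(h(\bs g)+1)$.
\item[(G2)] For each standard $j\ge1$ we can write
$\bs g=\gamma+j\bs g'$, with $\gamma\in\Gamma$ and
$\bs g'\in\ns\Gamma$, where $h(\bs g')\le2h(\bs g)/j+O(1)$.
\end{enumerate}

Finally, call $z\in L_H\setminus k_H$ \emph{divisible} if there are
elements $z'\in L_H\setminus k_H$, algebraic over $k_H(z)$, with
$\|z'\|$ arbitrarily small. By~\eqref{eq:back} and~(G2), ordinary
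terms and $x$-coordinates of group points are divisible whenever they
lie in $L_H\setminus k_H$.

\section{Zeros of Separated Systems}
\label{sec:main}

This section proves the main result, using three propositions that we
state along the way. For $\bs m\in\N^N$ write
$\bs u(\bs m)=(u_1(m_1),\ldots,u_N(m_N))$.

\begin{theorem}
\label{thm:main}
Let $u_1,\ldots,u_N$ be a separated system~\eqref{eq:system}, and let
$V\subseteq(\PP^1)^N$ be closed and defined over $\Qb$.
\begin{enumerate}
\item[(a)] The set $\{n\in\N:\bs u(n,\ldots,n)\in V\}$ is the union of
a finite set and finitely many arithmetic progressions.
\item[(b)] If every $f_i$ has degree at least two, then
$\{\bs n\in\N^N:\bs u(\bs n)\in V\}$ is semilinear.
\end{enumerate}
There is an algorithm that, given $N$, the $f_i$, the $a_i$, and $V$,
computes such a description of the set in each case.
\end{theorem}

Before the proof we record a consequence, which for polynomials is due
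to Ghioca, Tucker, and Zieve~\cite{GTZ08,GTZ12}.

\begin{corollary}
Let $f,g\in\Qb(z)$ have degree at least two. If an orbit of $f$ and an
orbit of $g$ in $\PP^1(\Qb)$ have infinite intersection, then
$f^v=g^{v'}$ for some $v,v'\ge1$.
\end{corollary}
\begin{proof}
The set of $(n,n')$ with $f^n(a)=g^{n'}(a')$ is infinite, and each
index determines the other. By part~(b) it contains a ray whose
direction $(v,v')$ has positive entries. Then $f^v$ and $g^{v'}$ agree
at infinitely many points.
\end{proof}

The proof of Theorem~\ref{thm:main} takes five steps. We treat both
parts together. Let $Z\subseteq\N^N$ be the set of $\bs n$ with
$\bs u(\bs n)\in V$, intersected with the diagonal in case~(a).

\medskip
\textbf{Step 1: Proof search.}
It suffices to prove the following statement.
\begin{quote}
$(*)$ For every model $M$ of $T$ and every $\bs n\in\ns Z$, there is a
standard semilinear set $S\subseteq Z$ with $\bs n\in\ns S$.
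\end{quote}
Indeed, by the compactness and completeness theorems, $(*)$ implies
that $T$ proves ``$Z\subseteq S$'' for some semilinear $S\subseteq Z$.
For any such $S$ we have $Z=S$.

To find $S$, we enumerate semilinear sets together with proofs in $T$
of $Z\subseteq S$ and certificates of $S\subseteq Z$. For the latter,
put $\Phi^{\bs v}=(f_1^{v_1},\ldots,f_N^{v_N})$. The map $\bs u$ sends
$\bs m+\sum_s\N\bs v_s$ into $V$ if and only if there is a closed set
$W\subseteq V$ over $\Qb$ with $\bs u(\bs m)\in W$ and
$\Phi^{\bs v_s}(W)\subseteq W$ for all $s$. (For necessity, take the
Zariski closure of the image.) These conditions on $W$ can be checked
by elimination, so the search terminates with the correct output.

\medskip
\textbf{Step 2: Sorting the coordinates.}
Fix $M$ and $\bs n$ as in $(*)$. If $n_i$ is standard, or if $a_i$ has
finite orbit, then $u_i$ is constant on a standard point or
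progression containing $n_i$. We substitute this constant into $V$ and
discard the coordinate. So assume that all $n_i$ and all orbits are
infinite.

Let $I_0$ be the set of $i$ for which $f_i$ is not ordinary. For
$i\in I_0$, if $f_i$ is conjugate to $z+1$ then $u_i(m)$ is a M\"obius
function of $m$. Otherwise $u_i(m)=\pi_i(g_i(m))$, where $g_i(m)$ lies
in a one-dimensional group and
\[
g_i(m+1)=\alpha_ig_i(m)+\tau_i .
\]
Here $\alpha_i=1$ if $f_i$ has degree one, and $|\alpha_i|>1$ if $f_i$
is special. Let $K$ be a number field over which all these data are
defined, and which contains the $\alpha_i$ and their complex
conjugates.

Let $\bs g(\bs m)$ be the tuple of the $g_i(m_i)$, and let
$\bs b(\bs m)$ be the tuple of all $\alpha_i^{m_i}$ and
$\overline\alpha_i^{\,m_i}$ with $\alpha_i\ne1$. The points
$\bs g(\bs m)$ lie in a finitely generated group $\Gamma$, and their
image in any finite quotient is ultimately periodic in each $m_i$. A
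homomorphism $\Gamma\to\Z$ sends $\bs g(\bs m)$ to
\begin{equation}
c_0+c_1m+\ell(\bs b(\bs m)),
\label{eq:coord}
\end{equation}
where $c_0,c_1\in K$ and $\ell$ is a linear form over $K$. The term
$c_1m$ occurs only in case~(a), where $m$ is the common index. Put
$\nu=n$, the common entry of $\bs n$, in case~(a), and $\nu=0$ in
case~(b). Then every $u_i(n_i)$ with $i\in I_0$ is rational over
$K(\nu,\bs g(\bs n))$.

The other $u_i(n_i)$ are ordinary terms. Divide them into classes
$I_1,\ldots,I_r$ according to pairwise algebraic dependence over $K$.
Let $W_s$ be the locus over $K$ of $(u_i(n_i))_{i\in I_s}$, for
$0\le s\le r$. We shall prove two assertions.
\begin{enumerate}
\item[(i)] For each $s$ there is a standard semilinear set
$S_s\subseteq\N^{I_s}$ such that $\ns S_s$ contains $(n_i)_{i\in I_s}$
and $(u_i(m_i))_{i\in I_s}\in W_s$ for all $\bs m\in S_s$.
\item[(ii)] The locus of $\bs u(\bs n)$ over $K$ is
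$W_0\times\cdots\times W_r$.
\end{enumerate}
This locus lies in $V$. Hence $(*)$ will follow with
$S=S_0\times\cdots\times S_r$, intersected with the diagonal in
case~(a).

\medskip
\textbf{Step 3: Coordinates from groups.}
We prove~(i) for $s=0$. The following is proved in
Section~\ref{sec:coset}.

\begin{proposition}
\label{prop:coset}
Let $\bs g$ be a group point of a product group $G$, and let $F$ be
$K$, $k_H$, or $L_H$. The locus of $\bs g$ over $F$ is a coset of a
connected algebraic subgroup $G'$ defined over $K$.
\end{proposition}

Let $q:G\to G/G'$ be the quotient map. Then $q(\bs g)$ is
$F$-rational, and every $\bs g'\in\Gamma$ with $q(\bs g')=q(\bs g)$
lies on the locus. Write $q(\Gamma)\cong\Z^{r'}\times\Delta'$ with
$\Delta'$ finite. Since $G/G'$ is isogenous to a product group, (G1)
shows that the integer coordinates of $q(\bs g)$ are standard if
$F=K$, and are $o(H)$ if $F=k_H$.

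\emph{Case~(b).} Take $F=K$, and first apply the proposition to
$\bs b(\bs n)$. The condition $q(\bs b(\bs m))=q(\bs b(\bs n))$ is a
standard system of linear equations and congruences in $\bs m$. For
its solutions, $\bs b(\bs m)$ satisfies every equation over $K$ that
$\bs b(\bs n)$ does.

Now apply the proposition to $\bs g(\bs n)$, with quotient map $q'$.
Each integer coordinate~\eqref{eq:coord} of $q'(\bs g(\bs n))$ is
standard. This is an equation over $K$ for $\bs b(\bs n)$, so the
coordinate takes the same value at the solutions $\bs m$ above. Adding
congruences and lower bounds on the $m_i$ fixes the finite component
too. On the resulting semilinear set, $\bs g(\bs m)$ lies on the locus
of $\bs g(\bs n)$, as required.

\emph{Case~(a).} Take $H=n$ and $F=k_H$, and note that $n\in k_H$. The
integer coordinates of $q(\bs b(n))$ are standard multiples of $n$ and
are $o(n)$, so they vanish. Hence there is a standard $p\ge1$ such
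that $\bs b(m)$ lies on the locus of $\bs b(n)$ over $k_H$ for all
standard $m\equiv n\pmod p$.

Consider an integer coordinate~\eqref{eq:coord} of $q'(\bs g(n))$. It
is $o(n)$, so $\ell(\bs b(n))\in k_H$. Therefore
$\ell(\bs b(m))=\ell(\bs b(n))$ throughout the progression. All the
bases in $\bs b$ have modulus greater than one, so this common value
is zero. Then $c_0+c_1n=o(n)$, and $c_1=0$. After refining the
progression and removing an initial segment, we thus have
$q'(\bs g(m))=q'(\bs g(n))$ on it.

Suppose that a polynomial $P$ over $K$ vanishes at $(n,\bs g(n))$. As
$n\in k_H$, we get $P(n,\bs g(m))=0$ for $m$ in the progression. As
$n$ is transcendental over $K$, also $P(m,\bs g(m))=0$. This
proves~(i) for $s=0$.

\medskip
\textbf{Step 4: Dependent ordinary terms.}
The next proposition is proved in Section~\ref{sec:curves}.

\begin{proposition}
\label{prop:pair}
Let $z=f^n(a)$ and $z'=g^{n'}(a')$ be ordinary terms, and put
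$H=h(z)$. Suppose that $z'\in L_H\setminus k_H$ and that $z,z'$ are
algebraically dependent over $k_H$. Then they are algebraically
dependent over $K$. Moreover there are standard $v,v'\ge1$ such that
the locus over $K$ of $(f^{n-tv}(a),g^{n'-tv'}(a'))$ is the same for
all $t\in\N$.
\end{proposition}

The hypotheses hold in particular if $z,z'$ are dependent over $K$.
Fix $s\ge1$, and in this step restrict all tuples to $I_s$. We apply
the proposition to the pairs formed by one fixed coordinate and each
of the others. This gives a standard $\bs v$ with positive entries
such that the loci $C_t$ of $\bs u(\bs n-t\bs v)$, for $t\in\N$, all
have the same projections to these pairs. There are only finitely many
such curves, and $\Phi^{\bs v}(C_{t+1})=C_t$. Hence the sequence $C_t$
is periodic. Replacing $\bs v$ by a multiple, we have $C_t=W_s$ for
all $t\in\N$. The degree of $\Phi^{\bs v}$ on $W_s$ equals
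$(\deg f_i)^{v_i}$ for every $i$, which determines $\bs v$ up to a
scalar.

Inside $M$, choose the largest $t\in\ns\N$ such that
$\bs m=\bs n-t\bs v$ is non-negative and $\bs u(\bs m)\in W_s$.
Suppose that some $m_i$ is infinite. Then $\bs u(\bs m)$ has locus
$W_s$, so all $m_i$ are infinite. The preceding paragraph then applies
to $\bs m$ and contradicts the maximality of $t$. Thus $\bs m$ is
standard, and (i) holds with $S_s=\bs m+\N\bs v$.

\medskip
\textbf{Step 5: Independence.}
A \emph{circuit} is a minimal algebraically dependent set over $k_H$.
The last ingredient is proved in Section~\ref{sec:circuit}.

\begin{proposition}
\label{prop:circuit}
Let $z$ be an ordinary term and $H=h(z)$. Then $z$ lies in no circuit
of three or more divisible elements. Nor does it form a circuit with
the $x$-coordinate of a group point.
\end{proposition}

Choose one term from each of $I_1,\ldots,I_r$, and write
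$\bs g=\bs g(\bs n)$. We claim that these terms are algebraically
independent over $K(\nu,\bs g)$. Otherwise let $z_1,\ldots,z_p$ be a
minimal dependent subfamily, with $z_1$ of largest height $H$. Then
$\nu\in k_H$, and $z_1$ is algebraic over
$K(\nu,\bs g,z_2,\ldots,z_p)$.

By Proposition~\ref{prop:coset}, the locus of $\bs g$ over $L_H$ is a
coset of some $G'$. Let $\bs c$ be the image of $\bs g$ in a product
group isogenous to $G/G'$. It is an $L_H$-rational group point. The
transcendence degree of $\bs g$ is $\dim G'$ over every field between
$K(\bs c)$ and $L_H$. It follows that $z_1$ is already algebraic over
$K(\nu,\bs c,z_2,\ldots,z_p)$.

Since $z_1\notin k_H$, it lies in a circuit of at least two elements,
drawn from the $z_i$ and the $x$-coordinates of $\bs c$. These
elements lie in $L_H\setminus k_H$ and are therefore divisible. By
Proposition~\ref{prop:circuit} the circuit is $\{z_1,z_i\}$ for some
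$i$. By Proposition~\ref{prop:pair}, $z_1$ and $z_i$ are dependent
over $K$. But they belong to different classes, so the claim is
proved.

The locus of $\bs u(\bs n)$ therefore has dimension $\dim W_0+r$. It
lies in the irreducible variety $W_0\times\cdots\times W_r$, which has
the same dimension. This proves~(ii), and with it
Theorem~\ref{thm:main}.

\section{Heights of Derivatives}
\label{sec:der}

In this section we prove Propositions~\ref{prop:coset}
and~\ref{prop:circuit}. Given an infinite $H$, we write $k=k_H$ and
$L=L_H$.

\subsection{Two consequences of Vojta's inequality}

Let $X$ be a smooth projective model over $K$ of a finitely generated
subfield of $L$ containing $K$. The inclusion of this field in $\ns K$
defines a point $P\in X(\ns K)$ that lies in no standard proper closed
subset. For a divisor $D$ on $X$ we have $h_D(P)=O(H)$; let $\|D\|$ be
the real number infinitely close to $h_D(P)/H$. This function is
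additive, depends only on the class of $D$, and is non-negative on
effective divisors. If $z:X\to\PP^1$ is a non-constant morphism then
$\|z^*\infty\|=\|z\|$. Theorem~\ref{thm:vojta}, taken for every
standard $\varepsilon$, says that
\begin{equation}
\|K_X\|\le0 .
\label{eq:canonical}
\end{equation}
By resolution of singularities we may choose $X$ so that any finitely
many given functions are morphisms.

\begin{lemma}
\label{lem:der}
Let $z_1,\ldots,z_t\in L$ be algebraically independent over $k$, and
let $w\in L$ be algebraic over $k(z_1,\ldots,z_t)$. Then
\[
\|\partial w/\partial z_i\|\le2\|w\|+2\|z_1\|+\cdots+2\|z_t\|.
\]
\end{lemma}
\begin{proof}
Choose $b_1,\ldots,b_r\in k$, algebraically independent over $K$, such
that $w$ is algebraic over $K(\bs b,\bs z)$. We may assume that
$\phi=\partial w/\partial z_i$ is non-constant. Let $X$ be a model of
$K(\bs b,\bs z,w)$ on which these generators and $\phi$ are morphisms.
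Put
\[
\omega=db_1\wedge\cdots\wedge db_r\wedge dz_1\wedge\cdots\wedge dz_t .
\]
Replacing $dz_i$ by $dw$ gives $\phi\omega$. Both forms are sections
of
\[
D=K_X+2\sum_l b_l^*\infty+2\sum_l z_l^*\infty+2w^*\infty .
\]
Hence $D-\phi^*\infty$ is equivalent to an effective divisor, and
$\|\phi\|\le\|D\|$. Now use~\eqref{eq:canonical} and $\|b_l\|=0$.
\end{proof}

\begin{lemma}
\label{lem:curve}
Let $F\subseteq L$ be a function field of one variable over $k$. Then
$F$ has genus at most one, and there is $\eta>0$ such that
$\|\phi\|=\eta\deg\phi$ for all $\phi\in F$.
\end{lemma}
\begin{proof}
Take any two non-constant elements of $F$. The curve and these
elements are defined over a finitely generated field $k_0$ with
$K\subseteq k_0\subseteq k$. Choose a morphism $X\to B$ of smooth
projective varieties over $K$ whose generic fibre is this curve over
$k_0$, and such that both elements are morphisms on $X$. Divisors
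pulled back from $B$ have $\|D\|=0$.

If $D$ has positive degree on the generic fibre, then a positive
multiple of $D$ plus a divisor from $B$ is equivalent to an effective
divisor. Thus $\|D\|\ge0$. By additivity, $\|D\|=\eta\deg D$ for some
$\eta$ and all $D$. Non-constant elements have $\|\phi\|>0$, so
$\eta>0$. This gives the second assertion, and~\eqref{eq:canonical}
gives the first.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:coset}}
\label{sec:coset}

Connected algebraic subgroups of $G$ are defined over $\Qb$. So one
that is defined over $F$ is defined over $K$.

Suppose first that $F=k$ and that $\bs g=(c_1,\ldots,c_r)$ is
$L$-rational. We may omit the components that are $k$-rational. Put
$\omega_i=dx(c_i)/y(c_i)$, a differential of $k(\bs g)$ over $k$, and
number the components so that $x(c_1),\ldots,x(c_t)$ is a
transcendence basis. Write $\omega_l=\sum_{i\le t}b_{li}\omega_i$.

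Take $\bs g=\gamma+j\bs g'$ as in~(G2). Each $\omega_i$ is $j$ times
the corresponding differential for $\bs g'=(c_1',\ldots,c_r')$.
Therefore
\[
b_{li}=\frac{y(c_i')}{y(c_l')}\,
\frac{\partial x(c_l')}{\partial x(c_i')},
\]
and Lemma~\ref{lem:der} gives $\|b_{li}\|\ll1/j$. Since $j$ is
arbitrary, $b_{li}\in k$. The tangent spaces of the locus of $\bs g$
are thus translates of a single subspace of the Lie algebra. In
characteristic zero this makes the locus a coset.

In general, let $W$ be the locus of $\bs g$ over $F$. Divide by the
identity component of its stabiliser and apply an isogeny onto a
product group. We may then assume that the stabiliser is finite, and
must show that $W$ is a point. If it is not, then $\bs g$ is not
$F$-rational. For each of the three choices of $F$, the number
$H'=h(\bs g)$ is then infinite and $F\subseteq k_{H'}$. By the first
part, the locus of $\bs g$ over $k_{H'}$ is $\bs g+G_1$ for some $G_1$
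of positive dimension, and it lies in $W$. The condition
$w+G_1\subseteq W$ is closed and defined over $F$. It holds at
$w=\bs g$, hence on all of $W$. This contradicts the finiteness of the
stabiliser. \qed

\subsection{Proof of Proposition~\ref{prop:circuit}}
\label{sec:circuit}

Write $z_1=z=f^n(a)$ and $d=\deg f$. Suppose that
$\{z_1,\ldots,z_t,w\}$ is a circuit of one of the two excluded kinds.
Thus either $t\ge2$ and all elements are divisible, or $t=1$ and
$w=x(c)$ for a group point $c$ of a one-dimensional group. We shall
show that $f$ is special.

Let $E$ be the algebraic closure of $k(z_1,\ldots,z_t)$ in $L$, with
its commuting derivations $\partial_i=\partial/\partial z_i$. Call a
sequence $(\theta_j)_{j\in\N}$ in $E$ \emph{small} if
$\|\theta_j\|\ll d^{-j}$ as $j\to\infty$. Put $z_{1,j}=f^{n-j}(a)$,
which is small by~\eqref{eq:back}. By divisibility, choose small
sequences $(z_{i,j})_j$ for $i\ge2$ and $(w_j)_j$, whose terms lie
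outside $k$ and are algebraic over $k(z_i)$ and $k(w)$ respectively.

Let $\lambda_{i,j}=dz_i/dz_{i,j}$. It is non-zero and is killed by
$\partial_l$ for $l\ne i$. The partial derivatives with respect to
$z_{1,j},\ldots,z_{t,j}$ are $\partial_{i,j}=\lambda_{i,j}\partial_i$.
Small sequences are closed under the field operations. By
Lemma~\ref{lem:der}, if $(\theta_j)$ is small then so is
$(\partial_{i,j}\theta_j)$.

\medskip
\textbf{Step 1: Weights.}
Say that $\theta\in E$ has \emph{weight} $\bs p\in\Z^t$ if the
sequence $\theta\prod_i\lambda_{i,j}^{p_i}$ is small. Weights add
under multiplication. Write $\bs e_i$ for the unit vectors. We have
three further rules.
\begin{enumerate}
\item[(W1)] An element of weight $\bs0$ lies in $k$.
\item[(W2)] If $\theta$ has weight $\bs p$ and $p_l=0$, then
$\partial_l\theta$ has weight $\bs p+\bs e_l$.
\item[(W3)] The element $\rho_{il}=\partial_iw/\partial_lw$ is
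non-zero and has weight $\bs e_i-\bs e_l$.
\end{enumerate}
The first is immediate, and the second follows on applying
$\partial_{l,j}$. For the third, minimality of the circuit gives
$\partial_iw\ne0$ for all $i$, and
$\rho_{il}\lambda_{i,j}/\lambda_{l,j}
=\partial_{i,j}w_j/\partial_{l,j}w_j$.

Let $\Sch\phi=(\phi''/\phi')'-\frac12(\phi''/\phi')^2$ be the
Schwarzian derivative. Call $s\in E$ \emph{projective} if the sequence
\begin{equation}
s_j:=\lambda_{1,j}^2\,s+(\Sch f^j)(z_{1,j})
\label{eq:sj}
\end{equation}
is small. If $s$ is projective and $l\ne1$, then $\partial_ls$ has
weight $2\bs e_1+\bs e_l$. Adding an element of weight $2\bs e_1$ to a
projective element gives another.

Suppose that $\theta\ne0$ has weight $\bs p$ with $p_1\ne0$. Put
\[
\gamma=\frac{\partial_1\theta}{p_1\theta},\qquad
s(\theta)=\partial_1\gamma-\tfrac12\gamma^2 .
\]
Then $s(\theta)$ is projective. Indeed, logarithmic differentiation
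shows that
$\gamma_j=\lambda_{1,j}\gamma+\partial_{1,j}\lambda_{1,j}/\lambda_{1,j}$
is small. Since $\lambda_{1,j}=(f^j)'(z_{1,j})$, expanding
$\partial_{1,j}\gamma_j-\frac12\gamma_j^2$ gives
exactly~\eqref{eq:sj}.

\medskip
\textbf{Step 2: Removing the other variables.}
We show that some projective element is algebraic over $k(z_1)$, that
is, killed by $\partial_2,\ldots,\partial_t$.

If $t=1$, put $\theta=\partial_1x(c)/y(c)$, which is non-zero.
By~(G2), $c$ is a standard translate of $d^jc_j$ for a group point
$c_j$ such that $(x(c_j))$ is small. Then
$\lambda_{1,j}\theta=d^j\,\partial_{1,j}x(c_j)/y(c_j)$ is small too,
because standard integers lie in $k$. So $\theta$ has weight
$\bs e_1$, and we take $s(\theta)$.

Let $t\ge2$. We are done unless $\partial_ls(\rho_{12})\ne0$ for some
$l\ne1$. In that case $\theta=\rho_{1l}\,\partial_ls(\rho_{12})$ is a
non-zero element of weight $3\bs e_1$. If $\theta$ is killed by
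$\partial_2,\ldots,\partial_t$, then so is $s(\theta)$, and we are
again done.

Otherwise $\partial_m\theta/\theta$ is non-zero of weight $\bs e_m$
for some $m\ne1$. Multiplying by $\rho_{im}$, we obtain a non-zero
$\theta_i$ of weight $\bs e_i$ for every $i$. By (W1) and (W2),
\begin{equation}
\partial_l\theta_i=c_{il}\theta_i\theta_l\qquad(i\ne l)
\label{eq:structure}
\end{equation}
with constants $c_{il}\in k$. The following calculation, carried out
in Appendix~\ref{app:const}, finishes the step.

\begin{claim}
\label{claim:const}
If~\eqref{eq:structure} holds, then there is $\kappa\in k$ such that
$s(\theta_1)-\kappa\theta_1^2$ is killed by
$\partial_2,\ldots,\partial_t$.
\end{claim}

\textbf{Step 3: Counting poles.}
Let $s$ be projective and algebraic over $k(z_1)$, and put
$F_j=k(s,z_{1,j})$. The degree $\delta_j=[F_j:k(z_{1,j})]$ is
non-increasing, so it is constant for $j\ge j_0$. By
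Lemma~\ref{lem:curve}, the degree of $s_j\in F_j$ is
$\delta_j\|s_j\|/\|z_{1,j}\|$, which is bounded.

For $j\ge j_0$ the minimal polynomial of $s$ over $k(z_{1,j})$ does
not depend on $j$. Let $\overline s$ be the mean of its roots. The
trace of $s_j$ to $k(z_{1,j})$, divided by $\delta_j$, is
\[
\sigma_j(z_{1,j}):=\lambda_{1,j}^2\,\overline s+(\Sch f^j)(z_{1,j}).
\]
The poles of the rational function $\sigma_j$ lie below those of
$s_j$, so they are bounded in number. The chain rule for the
Schwarzian gives
\begin{equation}
\sigma_{j+1}=(\sigma_j\circ f)\,(f')^2+\Sch f .
\label{eq:pullback}
\end{equation}
All the $\sigma_j$ are defined over one finitely generated extension
of $K$, which we embed in $\CC$. The next claim, proved in
Appendix~\ref{app:sch}, gives the desired contradiction.

\begin{claim}
\label{claim:sch}
Let $\deg f\ge2$. If $\sigma_0,\sigma_1,\ldots\in\CC(z)$
satisfy~\eqref{eq:pullback} and have a bounded number of poles, then
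$f$ is special.
\end{claim}

This completes the proof of Proposition~\ref{prop:circuit}. \qed

\section{Towers of Curves of Small Genus}
\label{sec:curves}

It remains to prove Proposition~\ref{prop:pair}. We deduce it from a
geometric statement, whose proof does not use Vojta's inequality or
the model $M$.

Let $f,g\in\Qb(z)$ have degrees $d,e\ge2$, and let
$\Omega\supseteq\Qb$ be algebraically closed. A \emph{tower} is a
family $(Y_{j,l})_{j,l\in\N}$ of irreducible curves in
$\PP^1\times\PP^1$ over $\Omega$, each dominating both factors and of
geometric genus at most one, such that
\[
(f,\mathrm{id})(Y_{j+1,l})=Y_{j,l}=(\mathrm{id},g)(Y_{j,l+1}).
\]
Its \emph{base} is $Y_{0,0}$.

\begin{theorem}
\label{thm:tower}
If $f$ is ordinary, then the base of any tower is defined over $\Qb$,
and there are $v,v'\ge1$ with $Y_{tv,tv'}=Y_{0,0}$ for all $t\in\N$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
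The loci over $k_H$ of the points $(f^{n-j}(a),g^{n'-l}(a'))$ form a
tower by Lemma~\ref{lem:curve}. By Theorem~\ref{thm:tower} its base is
defined over $k_H\cap\Qb=K$. So for $(j,l)=(tv,tv')$ this curve is
also the locus over $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
We write $x,y$ for the two projections, regarded as functions on the
normalisation of a curve. Let $c$ be the ratio $\deg y/\deg x$ on the
base. In Steps 1--3 we assume that $\Omega=\Qb$, and we let $K$ be a
number field of definition for $f$, $g$, and the base.

\medskip
\textbf{Step 1: Measures and heights.}
On the base, $y^*\mu_g-c\,x^*\mu_f$ has total mass zero, so it equals
$dd^cu$ for a continuous function $u$. Also
$\hat h_g(y)\le C(\hat h_f(x)+1)$ there, for some $C$.

Let $Y$ be $Y_{j,l}$ or one of its conjugates over $K$, and let
$\pi:Y\to Y_{0,0}$ be induced by $(f^j,g^l)$. On $Y$ the ratio
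$\deg y/\deg x$ is $c_{j,l}=cd^j/e^l$. Pulling back by $\pi$ gives
\begin{equation}
y^*\mu_g-c_{j,l}\,x^*\mu_f=e^{-l}dd^c(u\circ\pi).
\label{eq:measure}
\end{equation}
Similarly, at points of $Y$ with $\hat h_f(x)=0$ we have
\begin{equation}
\hat h_g(y)\le Ce^{-l}.
\label{eq:smallheight}
\end{equation}
By Dirichlet's theorem choose $j_s,l_s\to\infty$ with
$d^{j_s}/e^{l_s}\to1$ and $d^{j_s}/e^{l_s}\le2$. Put
$Y_s=Y_{j_s,l_s}$.

\medskip
\textbf{Step 2: Graphs.}
Fix $R\ge5+6c$ disjoint discs $D_1,\ldots,D_R$ centred on the Julia
set of $f$. Let $D_i'\subset D_i$ be smaller concentric closed discs,
and put $\kappa=\min_i\mu_f(D_i')>0$.

Let $Y$ be any curve of genus at most one with $\deg x=\delta$ and
$\deg y\le2c\delta$. The components of the sets $x^{-1}(D_i)$ have
total degree $R\delta$ over the discs. A component of degree $m\ge2$
carries ramification at least $m-1\ge m/2$. By Riemann--Hurwitz the
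total ramification of $x$ is at most $2\delta$, so these components
have total degree at most $4\delta$. At most $6c\delta$ components
meet $y^{-1}\{0,1,\infty\}$. Hence at least $\delta$ components are
graphs of holomorphic maps $\phi:D_i\to\CC\setminus\{0,1\}$. We call
these \emph{good}.

Let $\mathcal H_i$ be the set of holomorphic
$\phi:D_i\to\CC\setminus\{0,1\}$ with $\phi^*\mu_g=c\mu_f$ on $D_i$.
The pull-back is defined through local potentials. It is thus
continuous in $\phi$, and it vanishes for constant $\phi$. By the
theorems of Montel and Hurwitz, $\mathcal H_i$ is compact.

In fact $\mathcal H_i$ is finite. Otherwise distinct elements $\phi_r$
converge to some $\phi\in\mathcal H_i$. Near a Julia point at which
$\phi$ is unramified, the maps $\phi^{-1}\circ\phi_r$ preserve $\mu_f$
and converge to the identity. This contradicts
Theorem~\ref{thm:levin}.

Let $\Sigma$ be the union over all $i$ of the graphs over $D_i'$ of
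the maps in $\mathcal H_i$. It is compact, and it is null for
$\mu_f\times\mu_g$ because $\mu_g$ has no atoms. Choose a continuous
function $\beta$ on $\PP^1\times\PP^1$, with values in $[0,1]$ and
equal to $1$ near $\Sigma$, such that
\begin{equation}
\int\beta\,d(\mu_f\times\mu_g)<\kappa/2 .
\label{eq:test}
\end{equation}
By Montel's theorem and~\eqref{eq:measure}, any sequence of good
graphs over $D_i$ on conjugates of $Y_s$, with $s\to\infty$, has a
subsequence converging to an element of $\mathcal H_i$. So for large
$s$ we have $\beta=1$ on the part over $D_i'$ of every such graph.
Consequently every conjugate $Y$ of $Y_s$ satisfies
\begin{equation}
\frac1{\deg x}\int_Y\beta\;x^*\mu_f\ge\kappa .
\label{eq:mass}
\end{equation}

\medskip
\textbf{Step 3: Equidistribution.}
Fix a large $s$. For $\xi\in\PP^1(\CC)$ let $\overline\beta(\xi)$ be
the mean of $\beta$ over the points above $\xi$ on all conjugates of
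$Y_s$, counted with multiplicity. This function is continuous, and
$\int\overline\beta\,d\mu_f\ge\kappa$ by~\eqref{eq:mass}. By
Theorem~\ref{thm:yuan}, its mean over the Galois orbit of $\xi$ is at
least $3\kappa/4$ for all but finitely many preperiodic points $\xi$
of $f$. That mean is a convex combination of means of $\beta$ over
Galois orbits of points of $Y_s$. Hence $Y_s$ has infinitely many
points with $\hat h_f(x)=0$ over whose Galois orbit $\beta$ has mean
at least $3\kappa/4$.

Suppose that infinitely many of the $Y_s$ are distinct. As there are
only countably many curves over $\Qb$, we can choose a generic
sequence among these points with $s\to\infty$. Their heights tend to
zero by~\eqref{eq:smallheight}, so Theorem~\ref{thm:yuan}
contradicts~\eqref{eq:test}.

Therefore one curve occurs as $Y_s$ for infinitely many $s$. For these
$s$ the ratio $c_{j_s,l_s}$ is constant, and so equals its limit $c$.
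Thus $d^{j_s}=e^{l_s}$, and $(j_s,l_s)$ is a multiple of the least
positive solution $(v_0,v_0')$ of this equation. The sequence
$(Y_{tv_0,tv_0'})_{t\in\N}$ is a backward orbit under
$(f^{v_0},g^{v_0'})$ that takes some value infinitely often. It is
therefore periodic. This proves the theorem for $\Omega=\Qb$.

Letting $t\to\infty$ in~\eqref{eq:measure} with $(j,l)=(tv,tv')$, we
find that $y^*\mu_g=c\,x^*\mu_f$ on the base. So the good graphs of
the base belong to the finite sets $\mathcal H_i$, which depend only
on $f,g,c$ and the chosen discs. An irreducible curve is determined by
any graph that it contains. Hence \emph{for given $c$, only finitely
many curves are bases of towers over $\Qb$}.

\medskip
\textbf{Step 4: Specialisation.}
Now let $\Omega$ be arbitrary. If the base is defined over $\Qb$, then
so is the whole tower, and we are done. Otherwise the base is the
generic member of a positive-dimensional family over $\Qb$ of curves
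of fixed bidegree. This family contains infinitely many irreducible
reduced curves $Y'$ over $\Qb$.

Extend the specialisation of $Y_{0,0}$ to $Y'$ to a place of $\Omega$
with residue field $\Qb$. Then $Y_{j,l}$ specialises to a curve inside
$(f^j,g^l)^{-1}(Y')$. Its components have geometric genus at most one,
since genus cannot increase under specialisation. So for all $j,l$ the
set of components of $(f^j,g^l)^{-1}(Y')$ of genus at most one is
finite and non-empty. These sets form an inverse system, and an
element of the inverse limit is a tower with base $Y'$. This
contradicts the last conclusion of Step~3.
\end{proof}

\appendix

\section{Deferred Proofs}

\subsection{Proof of Claim~\ref{claim:const}}
\label{app:const}

Put $\gamma=\partial_1\theta_1/\theta_1$ and let $l\ne1$.
By~\eqref{eq:structure},
\[
\partial_l\gamma=\partial_1(c_{1l}\theta_l)
=c_{1l}c_{l1}\theta_1\theta_l .
\]
Hence
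\[
\partial_ls(\theta_1)
=\partial_1\partial_l\gamma-\gamma\,\partial_l\gamma
=c_{1l}c_{l1}^2\,\theta_1^2\theta_l,
\qquad
\partial_l(\theta_1^2)=2c_{1l}\,\theta_1^2\theta_l .
\]
It suffices to show that $c_{l1}^2$ is the same for all $l$ with
$c_{1l}\ne0$, since we can then take $\kappa$ to be half this value.
(If there is no such $l$, take $\kappa=0$.)

For distinct $i,l,m$, comparing
$\partial_m(\partial_l\theta_i/\theta_i)$ with
$\partial_l(\partial_m\theta_i/\theta_i)$ gives
$c_{il}c_{lm}=c_{im}c_{ml}$. For three distinct indices $1,l,m$ we
thus have
\[
c_{1l}c_{lm}=c_{1m}c_{ml},\qquad
c_{l1}c_{1m}=c_{lm}c_{m1},\qquad
c_{m1}c_{1l}=c_{ml}c_{l1}.
\]
Using the second, first, and third of these in turn,
\[
c_{l1}^2\,c_{1l}c_{1m}
=c_{1l}c_{lm}\,c_{l1}c_{m1}
=c_{1m}c_{ml}\,c_{l1}c_{m1}
=c_{m1}^2\,c_{1l}c_{1m}.
\]
So $c_{l1}^2=c_{m1}^2$ whenever $c_{1l}c_{1m}\ne0$. \qed

\subsection{Proof of Claim~\ref{claim:sch}}
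\label{app:sch}

For a non-constant holomorphic map $\phi$, put
$\phi^*\sigma=(\sigma\circ\phi)(\phi')^2+\Sch\phi$. This operation
respects composition, and $\sigma_{j+l}=(f^l)^*\sigma_j$. We use it to
express $\sigma$ in any local coordinate, including at infinity. Call
$\sigma$ \emph{regular} at a point if this expression is holomorphic
there. There is a bound $B$ such that each $\sigma_j$ is regular
outside at most $B$ points.

Let $\mathcal E$ be the set of points with finite backward orbit under
$f$. It has at most two elements and is completely invariant. For
$p\notin\mathcal E$ the size of $f^{-l}(p)$ is unbounded. So for each
$j$ there are $l$ and $q\in f^{-l}(p)$ with $\sigma_{j+l}$ regular at
$q$.

Put $m=\deg_qf^l$, and choose local coordinates in which $f^l$ is
$w=\zeta^m$. In these coordinates
\[
\sigma_{j+l}(\zeta)
=m^2\zeta^{2m-2}\sigma_j(\zeta^m)+\frac{1-m^2}{2\zeta^2}.
\]
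The left-hand side is holomorphic, so
\[
\sigma_j(w)=\frac{1-m^{-2}}{2w^2}+O(1/w).
\]
The coefficient of $w^{-2}$ here does not depend on the local
coordinate. Hence $m$ depends only on $j$ and $p$; denote it by
$r_j(p)$.

A point $q$ that serves for $(j+1,p)$ also serves for $(j,f(p))$.
Therefore
\[
r_j(f(p))=(\deg_pf)\,r_{j+1}(p)\qquad(p\notin\mathcal E).
\]
By iteration, $r_j(p)$ is a multiple of $\deg_qf^l$ for all $l$ and
all $q\in f^{-l}(p)$. It is also one of these local degrees, so it is
their maximum. In particular $r_j(p)=r(p)$ is independent of $j$.
Taking $l=0$ shows that $r(p)=1$ wherever $\sigma_0$ is regular.
Setting $r=\infty$ on $\mathcal E$, we obtain a function as in
Theorem~\ref{thm:orbifold}. Thus $f$ is special. \qed

\end{document}
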